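\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\CSP}{CSP}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\bt}{\mathbf t}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{nothm}{Informal Claim}
\newtheorem*{RestA}{Theorem~\ref{THMBit}}
\newtheorem*{RestB}{Theorem~\ref{THMLevel}}
\newtheorem*{RestC}{Theorem~\ref{THMGadget}}

\begin{document}
\title{A CSP dichotomy for free amalgamation classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the dichotomy theorem for finite-domain CSPs from assignments of values to variables to assignments of values to tuples of variables. Fix finitely many forbidden irreducible structures and finitely many quantifier-free formulas. We consider the problem of deciding whether a given set carries a structure that avoids the former and satisfies given instances of the latter. This problem is in P if one explicit finite structure has a Siggers polymorphism, and it is NP-complete otherwise. This proves the Bodirsky--Pinsker conjecture for all reducts with injective relations of finitely bounded homogeneous structures with free amalgamation. It also gives a dichotomy for guarded monotone SNP with chordal patterns.
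\end{abstract}

\section{Introduction}

For a relational structure $\mathbb S$, the Constraint Satisfaction Problem $\CSP(\mathbb S)$ asks whether variables can be given values in $\mathbb S$ so that specified tuples of variables land in specified relations. For finite $\mathbb S$ its complexity is governed by the \emph{polymorphisms} of $\mathbb S$, the operations that preserve all its relations. We call an operation $s$ a \emph{Siggers operation} if
\[
s(x,y,x,z,y,z)=s(y,x,z,x,z,y)\quad\text{for all }x,y,z.
\]
The following theorem is due to Bulatov and Zhuk. A simplified proof is given in \cite{Zhuk24}, and the form of the criterion used here comes from \cite{Siggers}.

\begin{thm}[\cite{Bulatov17,Zhuk20}]\label{THMFinite}
Suppose $\mathbb S$ is a finite structure. Then $\CSP(\mathbb S)$ is in P if $\mathbb S$ has a Siggers polymorphism, and is NP-complete otherwise.
\end{thm}

Many combinatorial problems assign values to pairs or larger sets of variables. We may want to color the edges of a graph without creating certain colored cliques, or to orient them without creating certain tournaments. These problems are CSPs over infinite domains. The Bodirsky--Pinsker conjecture \cite{BPP,BOP} predicts that the dichotomy extends to every first-order reduct of a finitely bounded homogeneous structure, and it is the main open problem about such CSPs. It has been confirmed for particular base structures, mostly one at a time.

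Every problem in the scope of the conjecture reduces to a finite-domain CSP whose variables are the small sets of original variables \cite{BM}. The difficulty is to go back. Two sets that occur in a common constraint usually share elements, and each set carries only one value. So a hard instance of the finite CSP cannot in general be realized by actual sets. We show that, under free amalgamation, this restriction never makes the problem easier.

\subsection{A dichotomy for free amalgamation classes}

Fix a finite relational signature without nullary symbols. Two distinct elements of a structure are \emph{adjacent} if they occur together in a tuple of some relation. A structure is \emph{irreducible} if any two of its distinct elements are adjacent. Let $\mathcal F$ be a finite set of finite irreducible structures. Let $\K$ be the class of finite structures with no induced substructure isomorphic to a member of $\mathcal F$. The classes of this form are exactly the \emph{finitely bounded free amalgamation classes}. We assume that $\K$ contains a one-element structure.

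Let $\Gamma$ be a finite set of quantifier-free formulas. An instance of $\CSP(\K,\Gamma)$ consists of a finite set $V$ and constraints $\varphi(x_1,\dots,x_r)$, where $\varphi\in\Gamma$ and $x_1,\dots,x_r\in V$ are distinct. A \emph{solution} is a structure from $\K$ with universe $V$ in which all the constraints hold. Repeated variables can be simulated by adding to $\Gamma$ the formulas obtained by identifying variables. With only unary symbols we get all finite-domain CSPs.

Let $k$ bound the arities of the symbols and of the formulas, and the sizes of the members of $\mathcal F$. For a finite set $S$ let $T_S$ be the set of structures from $\K$ with universe $S$. We call them \emph{types} on $S$. Put $[j]=\{1,\dots,j\}$. The finite multi-sorted structure $\mathbb T$ has sorts $T_{[1]},\dots,T_{[k]}$ and the following relations:
\begin{itemize}
\item for every increasing map $[i]\to[j]$, the graph of the corresponding restriction $T_{[j]}\to T_{[i]}$;
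\item for every $j$-ary $\varphi\in\Gamma$ and every ordering $\mathbf x$ of $[j]$, the set of types on $[j]$ satisfying $\varphi(\mathbf x)$.
\end{itemize}

\begin{thm}\label{THMMain}
$\CSP(\K,\Gamma)$ is in P if $\mathbb T$ has a Siggers polymorphism, and is NP-complete otherwise.
\end{thm}

The criterion is decidable, since $\mathbb T$ can be computed from $\mathcal F$ and $\Gamma$. Irreducibility cannot simply be dropped: with arbitrary finite $\mathcal F$ such problems represent all of NP up to polynomial-time equivalence \cite{FV,KN}.

Call a relation \emph{injective} if each of its tuples has pairwise distinct entries. We say that $\mathbb S$ \emph{pp-constructs} a graph if the graph is homomorphically equivalent to one defined on a finite power of $\mathbb S$ by a primitive positive formula \cite{BOP}.

\begin{cor}\label{CORBP}
Suppose $\mathbb A$ is a finitely bounded homogeneous structure with free amalgamation, and $\mathbb S$ consists of finitely many injective relations first-order definable in $\mathbb A$. Then $\CSP(\mathbb S)$ is in P, or $\mathbb S$ pp-constructs $K_3$ and $\CSP(\mathbb S)$ is NP-complete.
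\end{cor}

This is the Bodirsky--Pinsker conjecture for these structures, with no restriction on the signature or the bounds of $\mathbb A$.

The hardness proof has three steps. Their formal versions are in Section~\ref{SECMain}. We divide the variables into finitely many \emph{levels} and assume that $\mathbb T$ has no Siggers polymorphism.

\begin{nothm}
There is a set $\sigma$ of levels with the following property. Even after the types on all sets of size less than $|\sigma|$ are frozen, the type on $\sigma$ carries a bit on which every polymorphism acts as a projection.
\end{nothm}

\begin{nothm}
For some level $v\in\sigma$, this projection is determined by the action of the polymorphism on the sets avoiding $v$.
\end{nothm}

\begin{nothm}
The variables on the other levels of $\sigma$ can be drawn from one finite pool shared by all gadgets. Over this pool there is a gadget that defines a finite graph with a triangle and without loops.
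\end{nothm}

\subsection{Colorings with forbidden patterns}

A \emph{coloring} of a structure assigns one of finitely many colors to every element and to every tuple of every relation. A \emph{pattern} is a finite colored structure whose adjacency graph is connected. For a finite set $\mathcal P$ of patterns we ask whether a given structure has a coloring that admits no color-preserving homomorphism from a member of $\mathcal P$. Finite unions of such problems are the problems of the logic GMSNP. Whether this logic has a dichotomy was asked in \cite{BCLW}. Recall that a graph is \emph{chordal} if it has no induced cycle of length at least four.

\begin{cor}\label{CORPatterns}
Suppose every pattern in $\mathcal P$ has a chordal adjacency graph. Then the coloring problem for $\mathcal P$ is in P or NP-complete.
\end{cor}

In particular, this covers any finite family of forbidden colored cliques, for any number of colors and any arity.

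\subsection{History and limitations}

For base structures with free amalgamation the conjecture was known for the random graph \cite{BP}, the Henson graphs \cite{BMPP}, unary structures \cite{BM}, and homogeneous uniform hypergraphs \cite{MNP}. For forbidden patterns, dichotomies were known for vertex colorings \cite{FV,BMM}, for orientations avoiding tournaments \cite{BG,BitterMottet}, and for some families of edge-colored patterns \cite{BaMoPe}.

Several ingredients below are borrowed. The reduction to a finite CSP is from \cite{BM}, and an arbitrary order on the variables is used in \cite{MNP}. Making a map depend only on types by means of Ramsey's theorem is the method of canonical functions \cite{BP}. The link between triangles, loops and the Siggers identity is from \cite{Bulatov05,Siggers}, and the way we compose cyclic operations is standard \cite{BK,Zhuk24}. The new steps are the three claims above.

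We do not prove either conjecture in full. The theorems in \cite{BP,BMPP,BM,MNP} allow constraints that leave open whether two variables are equal, and Corollary~\ref{CORBP} does not. Corollary~\ref{CORPatterns} does not cover patterns with long induced cycles.

\subsection{Structure of the paper}

Section~\ref{SECDef} contains definitions and the known results we use. In Section~\ref{SECMain} we derive Theorem~\ref{THMMain} from three statements. Two of them are proved in Section~\ref{SECBit} and the third in Section~\ref{SECGadget}, where we repeat their formulations. Section~\ref{SECCor} proves the corollaries.

\section{Definitions and auxiliary statements}\label{SECDef}

\subsection{Definitions}

\textbf{Free amalgams.}
Substructures are always induced. The \emph{free amalgam} of two structures that coincide on the intersection of their universes is their union, with no further tuples. Since the members of $\mathcal F$ are irreducible, we have:
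\begin{itemize}
\item[$(*)$] a finite structure is in $\K$ if all its irreducible substructures of size at most $k$ are in $\K$.
\end{itemize}
Hence $\K$ is closed under free amalgams, including disjoint unions. In particular every $T_S$ is nonempty.

\medskip\noindent\textbf{Levels.}
Suppose each element of a set has a \emph{level} in $[h]$. A subset is a \emph{transversal} if its elements have distinct levels. A structure is \emph{partite} if adjacent elements have distinct levels. We identify a transversal with its set of levels, so a structure from $\K$ induces a type on each transversal.

\medskip\noindent\textbf{Admissible families.}
For $t\in T_S$ and $S'\subseteq S$ we write $t|S'$ for the restriction, and we restrict tuples of types coordinatewise. Consider a family $f$ of possibly partial maps $f_S\colon T_S^n\to T_S$, indexed by the nonempty sets $S\subseteq[h]$. It is \emph{admissible} if the following hold whenever $f_S(\bt)$ is defined:
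\begin{enumerate}
\item[(A1)] $f_S(\bt)|S'=f_{S'}(\bt|S')$ for all nonempty $S'\subseteq S$;
\item[(A2)] if $\varphi\in\Gamma$, $\mathbf x$ is an ordering of $S$, and all entries of $\bt$ satisfy $\varphi(\mathbf x)$, then so does $f_S(\bt)$.
\end{enumerate}
Let $\mathbb T_h$ be the multi-sorted structure with sorts $T_S$, the graphs of the restrictions, and the unary relations appearing in (A2). Its polymorphisms are the admissible families of total maps.

Theorem~\ref{THMFinite} applies to multi-sorted structures. Indeed, take the disjoint union of the sorts and extend a Siggers polymorphism by a constant on mixed tuples.

\subsection{Auxiliary statements}

An operation $c$ is \emph{cyclic} if $c(x_1,\dots,x_p)=c(x_2,\dots,x_p,x_1)$, where $p\ge2$.

\begin{thm}[\cite{BJ,BK,Siggers}]\label{THMAlgebra}
Suppose $\mathbf A$ is a finite idempotent algebra and $p>|A|$ is a prime.
\begin{enumerate}
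\item[(a)] If $\mathbf A$ has no cyclic term operation of arity $p$, then some subalgebra of $\mathbf A$ has a two-element quotient on which all operations are projections.
\item[(b)] If $\mathbf A$ has a cyclic term operation, then it has a Siggers term operation.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{HN,Bulatov05,BOP}]\label{THMGraph}
Suppose $\mathbb G$ is a finite undirected graph with a triangle and without loops. Then $\CSP(\mathbb G)$ is NP-complete and $\mathbb G$ pp-constructs $K_3$.
\end{thm}

We use the Ne\v set\v ril--R\"odl theorem in the following form. It is obtained by applying the theorem once for each substructure of $Z_0$.

\begin{thm}[\cite{NR}]\label{THMRamsey}
Suppose $\mathcal Z$ is a class of finite relational structures closed under isomorphisms, substructures and free amalgams. For every linearly ordered $Z_0\in\mathcal Z$ and every $N$ there is a linearly ordered $Z\in\mathcal Z$ with the following property. Every $N$-coloring of the subsets of $Z$ admits a copy of $Z_0$ in which isomorphic ordered substructures have the same color.
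\end{thm}

\begin{lem}\label{LEMPullback}
Suppose $Y\in\K$, $\alpha$ maps a finite set $X$ to $Y$, and $\sim$ is an equivalence relation on $X$ containing the kernel of $\alpha$. Put a tuple from $X$ into a relation if its image is in that relation and no two distinct elements of the tuple are equivalent. The resulting structure is in $\K$, and $\alpha$ embeds every set of pairwise inequivalent elements into $Y$.
\end{lem}

\begin{proof}
The second claim is immediate. The elements of an irreducible substructure are pairwise inequivalent, so the first claim follows from $(*)$.
\end{proof}

\begin{lem}\label{LEMLevels}
Suppose $\mathbb T_h$ has a Siggers polymorphism for every $h$. Then so does $\mathbb T$.
\end{lem}

\begin{proof}
Let $f$ be a Siggers polymorphism of $\mathbb T_h$. Color each $S\subseteq[h]$ of size $j\le k$ by the operation $f_S$, transported to $T_{[j]}$ along the increasing bijection. The number of colors does not depend on $h$. By Ramsey's theorem, for large $h$ there is a $k$-element set within which the color of a subset depends only on its size. By (A1) and (A2) these $k$ operations form a Siggers polymorphism of $\mathbb T$.
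\end{proof}

\section{Proof of the main result}\label{SECMain}

\subsection{Main statements}

In this subsection and in Sections~\ref{SECBit} and~\ref{SECGadget} we fix $h$ such that $\mathbb T_h$ has no Siggers polymorphism.

\medskip\noindent\textbf{The core.}
Let $r$ be an endomorphism of $\mathbb T_h$ whose image has the least total size. Let $\mathbb U$ be the substructure on this image, with sorts $U_S\subseteq T_S$. Every endomorphism of $\mathbb U$ is bijective, and so is an automorphism. Also, $\mathbb U$ has no Siggers polymorphism, since composing one with $r$ would give one for $\mathbb T_h$.

\medskip\noindent\textbf{$m$-operations.}
A tuple of types on $S$ is \emph{$m$-flat} if its entries coincide on every subset of size less than $m$. This condition on pairs is an equivalence relation on $U_S$, whose classes we call \emph{$m$-fibres}. An \emph{$m$-operation} is an idempotent admissible family $f$ such that $f_S$ is defined exactly on the $m$-flat tuples from $U_S$ and takes values in $U_S$.

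By idempotence and (A1), an $m$-operation preserves every $m$-fibre. Therefore the $m$-operations are closed under composition. They include the projections, and they make every $m$-fibre a finite idempotent algebra.

\begin{thm}\label{THMBit}
There are $m\in[h]$, a set $\sigma\subseteq[h]$ of size $m$, and disjoint nonempty subsets $B_0,B_1$ of one $m$-fibre of $U_\sigma$ with the following property. Every $n$-ary $m$-operation $f$ has an index $\xi(f)\in[n]$ such that, for all $b_1,\dots,b_n\in B_0\cup B_1$, the type $f_\sigma(b_1,\dots,b_n)$ lies in the same set $B_j$ as $b_{\xi(f)}$.
\end{thm}

We fix such $m,\sigma,B_0,B_1$. Note that $\xi(f)$ is determined by $f_\sigma$, and that
\begin{equation}\label{EQComp}
\xi(f(g_1,\dots,g_n))=\xi(g_{\xi(f)}).
\end{equation}

\begin{thm}\label{THMLevel}
There is $v\in\sigma$ such that $\xi(f)=\xi(g)$ whenever $f$ and $g$ are $m$-operations of the same arity with $f_S=g_S$ for all $S\not\ni v$.
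\end{thm}

\noindent\textbf{Gadgets.}
A \emph{gadget} is an instance of $\CSP(\K,\Gamma)$ whose set of variables is a disjoint union
\[
\Omega\cup(D\times\{1,2\})\cup W.
\]
Every variable has a level, the variables of every constraint form a transversal, and all variables in $D\times\{1,2\}$ have the same level. We give $D$ this level too and put $Q=\Omega\cup D$. The two \emph{ends} of a solution are its restrictions to $\Omega\cup(D\times\{1\})$ and to $\Omega\cup(D\times\{2\})$, both regarded as structures on $Q$.

\begin{thm}\label{THMGadget}
There are a gadget $\I$ and structures $P_1,P_2,P_3$ on $Q$ such that
\begin{enumerate}
\item[(1)] for all distinct $a,b\in[3]$, some partite solution of $\I$ has ends $(P_a,P_b)$;
\item[(2)] no partite solution of $\I$ has equal ends.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{THMMain}}

Given a gadget $\I$ as in Theorem~\ref{THMGadget}, define a finite graph $\mathbb G$. Its vertices are the partite structures from $\K$ on $Q$. Vertices $P$ and $P'$ are joined if $\I$ has partite solutions with ends $(P,P')$ and with ends $(P',P)$. Then $\mathbb G$ has a triangle and no loops.

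Let $H$ be a finite connected graph with at least one edge, possibly with loops. The instance $\I(H)$ has one copy of $\Omega$ and a copy $D_x$ of $D$ for every vertex $x$. For every ordered pair $(x,y)$ forming an edge it has a copy of $\I$. This copy uses the common $\Omega$, has $D_x$ and $D_y$ in place of $D\times\{1\}$ and $D\times\{2\}$, and has its own private copy of $W$.

\begin{lem}\label{LEMReduction}
$\I(H)$ has a solution if and only if there is a homomorphism $H\to\mathbb G$.
\end{lem}

\begin{proof}
Suppose $Y$ is a solution. Let $P_x$ be the structure induced on $\Omega\cup D_x$, with all tuples that contain two distinct elements of one level removed. For an edge $(x,y)$, the natural map from the variables of $\I$ to those of $\I(H)$ preserves levels. Apply Lemma~\ref{LEMPullback} to this map, with $\sim$ meaning ``same level''. We get a partite solution of $\I$ with ends $(P_x,P_y)$. Thus $x\mapsto P_x$ is a homomorphism.

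Conversely, suppose $x\mapsto P_x$ is a homomorphism. Then $H$ has no loops. Joined vertices of $\mathbb G$ coincide on $\Omega$, so all the $P_x$ do. On every copy of $\I$ choose a partite solution with the prescribed ends, and let $Y$ be the union of these solutions.

No tuple of $Y$ meets two different sets $D_x$, as they have the same level. So a tuple without private variables lies in some $\Omega\cup D_x$, where all chosen solutions containing it agree. Hence every chosen solution is an induced substructure of $Y$, and all constraints hold.

Consider an irreducible substructure of $Y$. If it contains a private variable, it lies in the copy of $\I$ owning that variable. Otherwise it lies in one set $\Omega\cup D_x$. In both cases it is in $\K$, so $Y\in\K$ by $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMMain}]
The problem is clearly in NP.

Suppose $\mathbb T$ has a Siggers polymorphism. Given an instance, order $V$ arbitrarily. We build an instance of $\CSP(\mathbb T)$ with a variable of sort $T_{[j]}$ for every $j$-element subset of $V$, where $1\le j\le k$. Every inclusion of subsets gives a restriction constraint, and every original constraint gives a unary constraint. A solution of the new instance is a coherent choice of types on all small subsets. It defines a structure on $V$, which is in $\K$ by $(*)$. Conversely, every solution of the original instance gives such a choice. By Theorem~\ref{THMFinite} the problem is in P.

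Suppose $\mathbb T$ has no Siggers polymorphism. By Lemma~\ref{LEMLevels}, neither does some $\mathbb T_h$. Theorem~\ref{THMGadget} gives $\I$ and $\mathbb G$. Given a graph, discard its isolated vertices and take the disjoint union of the instances $\I(H)$ over its components $H$. By Lemma~\ref{LEMReduction} this reduces $\CSP(\mathbb G)$ to $\CSP(\K,\Gamma)$ in polynomial time. It remains to apply Theorem~\ref{THMGraph}.
\end{proof}

\section{Proof of Theorems \ref{THMBit} and \ref{THMLevel} (Finding a hard bit)}\label{SECBit}

\begin{RestA}
There are $m\in[h]$, a set $\sigma\subseteq[h]$ of size $m$, and disjoint nonempty subsets $B_0,B_1$ of one $m$-fibre of $U_\sigma$ with the following property. Every $n$-ary $m$-operation $f$ has an index $\xi(f)\in[n]$ such that, for all $b_1,\dots,b_n\in B_0\cup B_1$, the type $f_\sigma(b_1,\dots,b_n)$ lies in the same set $B_j$ as $b_{\xi(f)}$.
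\end{RestA}

\begin{proof}
Fix a prime $p$ larger than every $|U_S|$. All operations in this proof have arity $p$.

The $1$-operations are the idempotent polymorphisms of $\mathbb U$. None of them is cyclic. Otherwise Theorem~\ref{THMAlgebra}(b), applied to the product of the sorts, would give a Siggers polymorphism of $\mathbb U$. On the other hand, $(h+1)$-flat tuples are constant, so there is a cyclic $(h+1)$-operation. Choose $m\in[h]$ such that there is a cyclic $(m+1)$-operation $c'$ but no cyclic $m$-operation.

Let $\bt^{(i)}$ denote the $i$-th cyclic shift of $\bt$, and write
\[
(g\star f)(\bt)=g\bigl(f(\bt^{(0)}),\dots,f(\bt^{(p-1)})\bigr).
\]
If $g$ is cyclic on a fibre, then so is $g\star f$. If $f$ is cyclic on a fibre, then $g\star f=f$ there, by idempotence.

Assume that for every $m$-fibre of every $U_\sigma$ with $|\sigma|=m$, some $m$-operation is cyclic on that fibre. Combining these operations with $\star$, we get one $m$-operation $c$ that is cyclic on all such fibres.

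Let $\bt$ be an $m$-flat tuple from any $U_S$. By (A1), the types $c(\bt^{(0)}),\dots,c(\bt^{(p-1)})$ coincide on all subsets of $S$ of size at most $m$. So they form an $(m+1)$-flat tuple, and $c'$ can be applied to them. The family $c'\star c$ is therefore defined on all $m$-flat tuples. It is admissible, idempotent and cyclic, which contradicts the choice of $m$.

Hence some $m$-fibre of some $U_\sigma$ with $|\sigma|=m$ has no cyclic term operation of arity $p$. Let $B_0,B_1$ be the two classes given by Theorem~\ref{THMAlgebra}(a).
\end{proof}

\begin{RestB}
There is $v\in\sigma$ such that $\xi(f)=\xi(g)$ whenever $f$ and $g$ are $m$-operations of the same arity with $f_S=g_S$ for all $S\not\ni v$.
\end{RestB}

\begin{proof}
Assume that there is no such $v$. Then for every $v\in\sigma$ there are $m$-operations $f^v,g^v$ that agree on all $S\not\ni v$ and have $\xi(f^v)\ne\xi(g^v)$. Substitute $x$ for the variable with index $\xi(f^v)$ and $y$ for all the others. Thus we may assume that $f^v,g^v$ are binary, $\xi(f^v)=1$ and $\xi(g^v)=2$.

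Start with the binary projections $a(x,y)=x$ and $b(x,y)=y$. For each $v\in\sigma$ in turn, replace the pair $(a,b)$ by
\[
\bigl(f^v(a,b),\,g^v(a,b)\bigr).
\]
By \eqref{EQComp} we always have $\xi(a)=1$ and $\xi(b)=2$. After the step for $v$, the operations $a$ and $b$ agree on all $S\not\ni v$. By idempotence, a step preserves their agreement on any $S$ where they already agreed. So at the end
\[
a_S=b_S\quad\text{whenever }\sigma\not\subseteq S.
\]

For an $m$-flat pair $(t,t')$ from $U_S$ put
\[
c_S(t,t')=\begin{cases}
a_S(t,t'),&\text{if }\sigma\subseteq S\text{ and }t|\sigma\in B_0,\\
b_S(t,t'),&\text{otherwise.}
\end{cases}
\]
The family $c$ is idempotent and satisfies (A2). To check (A1), let $S'\subseteq S$. If $\sigma\subseteq S'$, then the same case of the definition applies on $S$ and on $S'$. If $\sigma\not\subseteq S'$, then $a_{S'}=b_{S'}$ and the case is irrelevant. So $c$ is an $m$-operation.

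However, for $t\in B_0$ and $t'\in B_1$ both
\[
c_\sigma(t,t')=a_\sigma(t,t')\quad\text{and}\quad c_\sigma(t',t)=b_\sigma(t',t)
\]
lie in $B_0$. Hence $\xi(c)$ can be neither $1$ nor $2$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{THMGadget} (Building a gadget)}\label{SECGadget}

\subsection{Definitions}

Fix $v$ as in Theorem~\ref{THMLevel} and put $\tau=\sigma\setminus\{v\}$, so that $|\tau|=m-1$. Define $\pi_1,\pi_2\colon[6]\to[3]$ by listing their values:
\[
\pi_1=(1,2,1,3,2,3),\qquad \pi_2=(2,1,3,1,3,2).
\]
The pairs $(\pi_1(i),\pi_2(i))$ are exactly the six ordered pairs of distinct elements of $[3]$. For a triple $\bt=(t_1,t_2,t_3)$ put $\bt\pi_j=(t_{\pi_j(1)},\dots,t_{\pi_j(6)})$.

\medskip\noindent\textbf{Frames.}
A \emph{frame} is a finite set $Z=Z_1\sqcup\dots\sqcup Z_h\sqcup D$ together with six structures $Z^1,\dots,Z^6\in\K$ on the set
\[
Z^+=Z_1\sqcup\dots\sqcup Z_h\sqcup(D\times\{1,2\}).
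\]
The elements of $Z_\ell$ have level $\ell$, and those of $D$ and $D\times\{1,2\}$ have level $v$. Put $\Omega=\bigcup_{\ell\in\tau}Z_\ell$ and $Q=\Omega\cup D$. Let $\iota_j\colon Q\to Z^+$ fix $\Omega$ pointwise and send $d\in D$ to $(d,j)$. We require:
\begin{enumerate}
\item[(F1)] every $Z^i$ is partite;
\item[(F2)] the six structures coincide on every set of fewer than $m$ elements;
\item[(F3)] there are structures $P_1,P_2,P_3$ on $Q$ such that $\iota_j$ embeds $P_{\pi_j(i)}$ into $Z^i$ for all $i\in[6]$ and $j\in[2]$.
\end{enumerate}

We regard a frame as a relational structure on $Z$. It has a unary relation for each part. For each symbol $R$ and each $i\in[6]$, $j\in[2]$, it has the relation of all tuples that lie in the relation $R$ of $Z^i$ after every $d\in D$ is replaced by $(d,j)$. By (F1) no information is lost.

Frames are closed under substructures. They are also closed under free amalgams. Indeed, amalgamating two frames freely amounts to amalgamating freely the structures $Z^i$ and the structures $P_a$, and this preserves (F1)--(F3) and membership in $\K$.

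\medskip\noindent\textbf{Basic frames.}
We use two kinds of frames whose universe is a transversal with set of levels $S$.
\begin{itemize}
\item For an $m$-flat $\bt\in U_S^6$, the frame $E(\bt)$ has $D=\varnothing$ and $Z^i=t_i$. Condition (F3) holds because $|\tau|<m$.
\item For $v\in S$, $j\in[2]$ and an $m$-flat $\bt\in U_S^3$, the frame $E_j(\bt)$ has $D=\{d\}$ and one element of $Z_\ell$ for each $\ell\in S\setminus\{v\}$. Its structure $Z^i$ is the free amalgam of
\begin{align*}
&t_{\pi_j(i)}, &&\text{with $(d,j)$ on level $v$, and}\\
&t_{\pi_{3-j}(i)}|(S\cap\sigma), &&\text{with $(d,3-j)$ on level $v$.}
\end{align*}
These two structures coincide on $S\cap\tau$, since $\bt$ is $m$-flat. Flatness also gives (F2), and (F3) holds with $P_a=t_a|(S\cap\sigma)$.
\end{itemize}
The following properties are read off from the definitions, for nonempty $S'\subseteq S$.
\begin{enumerate}
\item[(B1)] The subframe of $E(\bt)$ on the levels $S'$ is $E(\bt|S')$.
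\item[(B2)] The subframe of $E_j(\bt)$ on the levels $S'$ is $E_j(\bt|S')$ if $v\in S'$, and is $E((\bt|S')\pi_j)$ otherwise.
\item[(B3)] If $S=\sigma$, then $E_1(\bt)=E_2(\bt)$.
\end{enumerate}

\subsection{The construction}

\begin{RestC}
There are a gadget $\I$ and structures $P_1,P_2,P_3$ on $Q$ such that
\begin{enumerate}
\item[(1)] for all distinct $a,b\in[3]$, some partite solution of $\I$ has ends $(P_a,P_b)$;
\item[(2)] no partite solution of $\I$ has equal ends.
\end{enumerate}
\end{RestC}

\begin{proof}
Let $Z_0$ be the disjoint union of all basic frames, ordered so that the levels do not decrease. Let $Z$ be the frame given by Theorem~\ref{THMRamsey} for $Z_0$ and
\[
N=1+\sum_{\varnothing\ne S\subseteq[h]}\bigl(|T_S|+|T_S|^2\bigr).
\]
The variables of $\I$ are the elements of $Z^+$, so that $W=\bigcup_{\ell\notin\tau}Z_\ell$. Its constraints are all $\varphi(\mathbf x)$ such that $\varphi\in\Gamma$, the tuple $\mathbf x$ lists a transversal of $Z^+$, and $\varphi(\mathbf x)$ holds in each of $Z^1,\dots,Z^6$.

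Every $Z^i$ is a partite solution of $\I$, and by (F3) its ends are $(P_{\pi_1(i)},P_{\pi_2(i)})$. This proves (1).

To prove (2), assume that $Y$ is a partite solution with equal ends. We use $Y$ to color the subsets of $Z$.
\begin{itemize}
\item A nonempty transversal disjoint from $D$ gets the type that $Y$ induces on it.
\item A transversal containing $d\in D$ gets the pair of types that $Y$ induces on it after $d$ is replaced by $(d,1)$ and by $(d,2)$, respectively.
\item All other subsets get one additional color.
\end{itemize}
Choose a copy of $Z_0$ as in Theorem~\ref{THMRamsey}. Inside this copy the order of a transversal is determined by its levels. So every basic frame has a well-defined color, shared by all its occurrences in the copy.

For an $m$-flat $\bt\in U_S^6$, let $F_S(\bt)$ be the color of $E(\bt)$. For an $m$-flat $\bt\in U_S^3$ and $j\in[2]$, put
\[
G^j_S(\bt)=\begin{cases}
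\text{the $j$-th component of the color of }E_j(\bt),&\text{if }v\in S,\\
F_S(\bt\pi_j),&\text{if }v\notin S.
\end{cases}
\]

The families $F,G^1,G^2$ are admissible. Condition (A1) follows from (B1) and (B2). For (A2), suppose all entries of $\bt$ satisfy $\varphi(\mathbf x)$. Then the formula holds in all six structures on the transversal of $Z^+$ from which the value is read. So it is a constraint of $\I$, and it holds in $Y$.

Next we claim that
\begin{equation}\label{EQEnds}
G^1_\sigma=G^2_\sigma .
\end{equation}
By (B3), $G^1_\sigma(\bt)$ and $G^2_\sigma(\bt)$ are the two components of the color of one transversal. This transversal is contained in $Q$, and the ends of $Y$ are equal, so the components coincide.

We now turn the three families into $m$-operations. Constant tuples are $m$-flat, so the maps
\[
e(t)=r(F(t,\dots,t)),\qquad e_j(t)=r(G^j(t,t,t))
\]
are endomorphisms of $\mathbb U$, hence automorphisms. Therefore
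\[
f=e^{-1}\circ r\circ F,\qquad g^j=e_j^{-1}\circ r\circ G^j
\]
are $m$-operations.

If $v\notin S$, then $e_j=e$ on $U_S$, and so $g^j_S(\bt)=f_S(\bt\pi_j)$. Theorem~\ref{THMLevel}, applied to $g^j$ and the ternary $m$-operation $\bt\mapsto f(\bt\pi_j)$, gives
\[
\xi(g^j)=\pi_j(\xi(f))\quad\text{for }j=1,2.
\]
Since $\pi_1(i)\ne\pi_2(i)$ for every $i$, we get $\xi(g^1)\ne\xi(g^2)$.

On the other hand, \eqref{EQEnds} shows that $e_1=e_2$ on $U_\sigma$, and then that $g^1_\sigma=g^2_\sigma$. Hence $\xi(g^1)=\xi(g^2)$. This contradiction proves (2).
\end{proof}

\section{Proof of the corollaries}\label{SECCor}

\begin{proof}[Proof of Corollary \ref{CORBP}]
Let $\K$ be the class of finite structures that embed into $\mathbb A$. Since $\mathbb A$ has quantifier elimination, each relation of $\mathbb S$ is the set of injective tuples satisfying some quantifier-free formula. Let $\Gamma$ consist of these formulas.

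An instance of $\CSP(\mathbb S)$ that repeats a variable inside a constraint is unsatisfiable. The remaining instances are those of $\CSP(\K,\Gamma)$, and the two notions of satisfiability agree on them. Indeed, a structure from $\K$ embeds into $\mathbb A$. Conversely, a satisfying assignment $\alpha$ into $\mathbb S$ is injective on the scope of each constraint, so Lemma~\ref{LEMPullback}, with $\sim$ the kernel of $\alpha$, gives a solution in $\K$.

Thus Theorem~\ref{THMMain} applies, and it remains to pp-construct $K_3$ when $\mathbb T$ has no Siggers polymorphism. Define a graph $\mathbb P$ on $A^Q$. Join $\mathbf a$ and $\mathbf b$ if they agree on $\Omega$ and the gadget $\I$ is satisfiable in $\mathbb S$ with values $(\mathbf a,\mathbf b)$ on its ends, and also with values $(\mathbf b,\mathbf a)$. This is a primitive positive definition.

A finite connected graph $H$ with an edge maps to $\mathbb P$ if and only if $\I(H)$ is satisfiable. By Lemma~\ref{LEMReduction} this happens if and only if $H$ maps to $\mathbb G$. So the same finite graphs map to $\mathbb P$ and to $\mathbb G$. Hence $\mathbb G\to\mathbb P$, and $\mathbb P\to\mathbb G$ by compactness. Thus $\mathbb S$ pp-constructs $\mathbb G$. By Theorem~\ref{THMGraph} and transitivity of pp-constructions \cite{BOP}, it pp-constructs $K_3$.
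\end{proof}

\begin{proof}[Proof of Corollary \ref{CORPatterns}]
We express the coloring problem as some $\CSP(\K,\Gamma)$.

For every pattern fix a rooted clique tree of its adjacency graph. This is a tree on the maximal cliques, called \emph{bags}, in which the bags containing any given element form a subtree. It exists by chordality. Neighboring bags intersect, because the pattern is connected. For a non-root bag $b$, let $\beta_b$ list its intersection with its parent.

The signature of $\K$ has a unary symbol for every element color and a symbol for every pair of an input symbol and a color. It also has a binary symbol $E$ and, for every non-root bag $b$, a symbol $X_b$ of arity $|\beta_b|$. A \emph{match} of a bag $b$ is a map $\alpha$ from $b$ to a structure such that:
\begin{itemize}
\item any two elements are sent to equal or $E$-related elements;
\item every colored element and tuple of the pattern inside $b$ is sent into the corresponding relation;
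\item $\alpha(\beta_c)\in X_c$ for every child $c$ of $b$.
\end{itemize}
Let $\K$ consist of the finite structures in which no root has a match and every match $\alpha$ of a non-root bag $b$ satisfies $\alpha(\beta_b)\in X_b$. A violation is witnessed by the image of a match, which is an irreducible substructure of bounded size. So $\K$ is a finitely bounded free amalgamation class.

Given an input structure, take its elements as variables. Impose $E(x,y)$ for all adjacent $x,y$. Require also that every element and every tuple has at least one color. Finitely many formulas suffice to write all such constraints.

Suppose this instance has a solution, and pick one color for each element and tuple. A color-preserving homomorphism from a pattern would restrict to a match of every bag, by induction from the leaves. This is impossible at the root, so the coloring avoids $\mathcal P$.

Conversely, suppose a coloring avoids $\mathcal P$. Interpret the color symbols by this coloring and $E$ by adjacency. Let $X_b$ consist of the images of $\beta_b$ under the color-preserving homomorphisms from the part of the pattern covered by $b$ and its descendants. By the subtree property, every match of $b$ combines with the homomorphisms witnessing its children into such a homomorphism. Therefore the resulting structure is in $\K$, and it is a solution.

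The same construction works in reverse for hardness. Given an instance of the coloring problem we have produced an equivalent instance of $\CSP(\K,\Gamma)$, and it remains to reduce $\CSP(\K,\Gamma)$ back. For this we restrict $\Gamma$ to the formulas that describe one input tuple. Such a formula states that the tuple and each of its elements have a color, and that its distinct elements are $E$-related. We add one formula stating that a single element has a color. The instance built above can be written with these formulas. Conversely, an instance over them is read as the input structure that has one tuple for each constraint of the first kind. Variables occurring in no constraint are discarded, since they can be added to any solution as a disjoint copy of a one-element member of $\K$. The given instance is equivalent to the one built from this input structure. Hence the coloring problem and $\CSP(\K,\Gamma)$ are polynomial-time equivalent, and Theorem~\ref{THMMain} completes the proof.
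\end{proof}

\end{document}
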